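\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amssymb}

\def\bA{\mathbb A}
\def\bC{\mathbb C}
\def\bF{\mathbb F}
\def\bQ{\mathbb Q}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\cP{\mathcal P}
\def\fS{\mathfrak S}
\def\fa{\mathfrak a}
\def\eps{\varepsilon}
\def\vol{\operatorname{vol}}
\def\ord{\operatorname{ord}}
\def\codim{\operatorname{codim}}
\def\Crit{\operatorname{Crit}}
\def\Sym{\operatorname{Sym}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\swapnumbers
\newtheoremstyle{stated}{}{}{\itshape}{}{\scshape}{.}{ }{}
\theoremstyle{stated}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\newtheoremstyle{told}{}{}{}{}{\scshape}{.}{ }{}
\theoremstyle{told}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
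\newtheorem{Par}[Theorem]{}
\numberwithin{equation}{Theorem}

\begin{document}

\title{The Singular Series of Tarry's Problem in Several Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and Statement of Results}

\begin{Par}
Let $d\ge1$ and $k\ge2$. Tarry's problem in $d$ variables asks for the number of
integer solutions $x_1,\dots,x_h,y_1,\dots,y_h\in\bZ^d$, in a large box, of the
Parsell--Vinogradov system
\begin{equation}\label{system}
\Phi_\alpha:=\sum_{i=1}^h(x_i^\alpha-y_i^\alpha)=0,\qquad 1\le|\alpha|\le k.
\end{equation}
There are $N$ equations, and their degrees in any one coordinate add up to $K$, where
$$
N=\binom{k+d}{d}-1,\qquad K=\binom{k+d}{d+1}.
$$
For $q\ge1$ and $a=(a_\alpha)\in(\bZ/q\bZ)^N$ put
$$
E(q,a)=q^{-d}\sum_{x\in(\bZ/q\bZ)^d}\exp\Big(\frac{2\pi i}{q}\sum_\alpha a_\alpha x^\alpha\Big),
$$
and for real $\sigma>0$ put
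$$
A_\sigma(q)=\sum_{\gcd(a,q)=1}|E(q,a)|^\sigma,\qquad
\fS(\sigma)=\sum_{q\ge1}A_\sigma(q).
$$
The arithmetic factor in the main term of the circle method is $\fS(2h)$, the
{\it singular series}.
\end{Par}

\begin{Question}\label{question}
For which $\sigma$ does $\fS(\sigma)$ converge\/{\rm?}
\end{Question}

Hua answered this for $d=1$ in 1952. We answer it for all $d$ and $k$:

\begin{Theorem}\label{main}
If $k\ge3$, then $\fS(\sigma)$ converges if and only if
$$
\sigma>\binom{k+d}{d+1}+d+1.
$$
If $k=2$, it converges if and only if $\sigma>2d+4$.
\end{Theorem}

Write $\sigma_0$ for the exponent in \eqref{main}. By orthogonality, the number of
solutions of \eqref{system} modulo $q$ is $q^{2hd-N}\sum_{r\mid q}A_{2h}(r)$. Hence:

\begin{Corollary}
The number of solutions of \eqref{system} modulo $q$ is $O(q^{2hd-N})$, uniformly in
$q$, if and only if $2h>\sigma_0$.
\end{Corollary}

\begin{Par}\textsc{Historical Remark:}
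Hua's exponent for $d=1$, $k\ge3$ is $k(k+1)/2+2$, see \cite{Hua}. The problem in
several variables was taken up by Arkhipov, Chubarikov and Karatsuba, see \cite{ACK}.
Chubarikov's estimate \cite[Theorem 2.6]{ACK} gives
\begin{equation}\label{chub}
|E(p^m,a)|\ll m^{d-1}p^{-m/k}\qquad(p\nmid a),
\end{equation}
and so convergence for $\sigma>k(N+1)=(d+1)K$. Bounds of this type suffice for the
asymptotic formula of Parsell, Prendiville and Wooley \cite{PPW}, but they are far from
sharp. For cubics in two and in three variables they require $\sigma>30$ and $\sigma>60$,
while $\sigma_0=13$ and $19$. As far as we know, the exponent was not known for any pair
$d\ge2$, $k\ge3$.

Two neighbouring problems have seen more progress. Guo and Zhang \cite{GZ} found the order of
magnitude of the number of solutions of \eqref{system}, up to an $\eps$ in the exponent.
The singular {\it integral} has convergence exponent $K+1$ for $d=1$ by \cite{ACK}, and
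$K+2$ for $d=2$ by Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}.
\end{Par}

\begin{Par}\textsc{The variety of solutions.}
Let $X_h\subset\bA^{2hd}_\bQ$ be the scheme defined by \eqref{system}. To prove \eqref{main}
one has to control every prime power at once, uniformly in the prime. We do this through the
singularities of $X_h$:
\end{Par}

\begin{Theorem}\label{rational}
$X_h$ has codimension $N$ and rational singularities if and only if $2h\ge K+d+1$.
\end{Theorem}

The link between rational singularities and bounded local densities is due to Aizenbud and
Avni \cite{AA}, and a version uniform in $p$ to Cluckers, Glazer and Hendel \cite{CGH}. We
derive the form we need from Denef's computation \cite{De}, see \eqref{padic}.

\begin{Par}\textsc{Outline of the proof.}
Singularities can be tested over $\bC$, and there contours can be moved. In \S\ref{sec:stat} we
use this to bound an oscillatory integral with phase $\re P$ by the volume of the set of points
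which are close, at every scale, to an approximate critical point of $P$. In \S\ref{sec:det} we
use differences of approximate critical values as coordinates on the space of polynomials. The
Jacobian is an interpolation determinant, and it is large if the stationary set contains the
vertices of a suitable simplex. If there is no such simplex we rescale, \S\ref{sec:scale}. The
resulting estimate controls the singularities of $X_h$, \S\ref{sec:sing}, and so the moduli $p^m$
with $m\ge2$. Prime moduli need a separate dimension count, \S\ref{sec:crit}. We prove
\eqref{main} and \eqref{rational} in \S\ref{sec:euler}. The facts on semialgebraic sets used
along the way are collected in \S\ref{sec:sa}.

Several ideas are borrowed. Bounding an oscillatory integral by a semialgebraic stationary set
is the method of \cite{BGZZ}, where the set is a sublevel set of the phase. Our examples for
divergence are $p$-adic versions of the thin slabs used there. The alternative between broad
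and narrow is that of Bourgain and Guth \cite{BG}. Estimating a determinant by differentiating
in directions adapted to a set goes back to Gressman \cite{Gr}.
\end{Par}

\begin{Notation}
Put $D(d,k)=\binom{k+d}{d}$ and $K(d,k)=\binom{k+d}{d+1}$, so that
\begin{equation}\label{pascal}
K(d,k)-K(d,k-1)=D(d,k-1)=K(d-1,k).
\end{equation}
Let $\cP\cong\bC^N$ be the space of complex polynomials of degree at most $k$ in $d$ variables,
modulo constants. We give it the Euclidean norm of the coefficients and Lebesgue measure, and
represent its elements by polynomials without constant term. $B(r)$ is the closed ball of
radius $r$ about the origin. Implied constants may depend on $d,k,h,\sigma,\eps$. Any other
dependence is shown by a subscript.
\end{Notation}

\section{The stationary set}\label{sec:stat}

For $P\in\cP$ and a smooth function $\chi$ supported in $B(1)\subset\bC^d$, let
$$
I(P,\chi)=\int_{\bC^d}\chi(x)e^{i\re P(x)}\,d\vol(x).
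$$
The aim of this section and the next two is:

\begin{Proposition}\label{level}
For every $\chi$ and every $s>K+d$,
$$
\vol\{P\in\cP:|I(P,\chi)|>\delta\}\ll_{\chi,s}\delta^{-s}\qquad(\delta>0).
$$
\end{Proposition}

We begin with a principle of non-stationary phase in which nothing is assumed about the higher
derivatives of the phase.

\begin{Lemma}\label{nonstat}
Let $Q$ be a polynomial of degree at most $k$, let $R\ge4$, and let
$\Gamma=\{(x,Q(x)/R)\}\subset\bC^{d+1}$. Assume that $|\nabla Q|\ge R$ at all points of
$\Gamma\cap B(2)$. Then for every smooth $a$ supported in $B(1)\subset\bC^{d+1}$ and every
$m\ge1$,
$$
\Big|\int a(x,Q(x)/R)\,e^{i\re Q(x)}\,d\vol(x)\Big|\ll_m R^{-(m-1)/2}\|a\|_{C^m}.
$$
\end{Lemma}

\begin{proof}
Write $w=(x,t)$ and $w'=(x',t')$ for points of $\Gamma$, and put $\eta=R^{-1/2}$. Consider the
compact sets
\begin{align*}
U&=\{(w,w')\in\Gamma\times\Gamma:\ |w'|\le1,\ |w-w'|\le2\eta,\ \im t\ge\im t'\},\\
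V&=\{(w,w')\in U:\ |w'|=1\ \text{ or }\ \im t\ge\im t'+\eta\}.
\end{align*}
The diagonal $\Gamma_0\subset U$, with its complex orientation, is a $2d$-cycle of the pair
$(U,V)$. By assumption, the gradient of $\im t$ along $\Gamma$ has length at least $1/\sqrt2$ on
$\Gamma\cap B(2)$. Move $w$ along this gradient at unit speed for time $2\eta$, keeping $w'$
fixed. This is a homotopy of pairs which carries $\Gamma_0$ into $V$. So $[\Gamma_0]=0$ in
$H_{2d}(U,V)$.

The sets $U,V,\Gamma_0$ have bounded complexity, so by \eqref{sa:tri} they have a common
triangulation of bounded complexity. There are finitely many possibilities for the simplicial
pair together with the cycle $\Gamma_0$. Therefore
$$
\Gamma_0=\partial C+C',
$$
where $C$ and $C'$ are simplicial chains with bounded coefficients, in $U$ and $V$ respectively.
By \eqref{sa:vol} they have bounded mass in $\bC^{2d+2}$.

Now we use an almost analytic extension of $a$. With $\partial$ denoting holomorphic
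derivatives, put
$$
\tilde a(w,w')=\sum_{|\beta|<m}\partial^\beta a(w')\frac{(w-w')^\beta}{\beta!},\qquad
\omega=\tilde a\;e^{iR(t+\overline{t'})/2}\,dx\wedge d\overline{x'},
$$
where $dx=dx_1\wedge\dots\wedge dx_d$. Our integral is a constant times $\int_{\Gamma_0}\omega$.
The function $\tilde a$ is holomorphic in $w$, and the sum for $\partial_{w'}\tilde a$ telescopes
to $O_m(|w-w'|^{m-1}\|a\|_{C^m})$. On $\Gamma\times\Gamma$ the forms $dw$ and $d\overline{w'}$
are killed by $dx\wedge d\overline{x'}$, so there
$$
d\omega=e^{iR(t+\overline{t'})/2}\,\partial_{w'}\tilde a\wedge dx\wedge d\overline{x'}.
$$
The exponential has modulus $e^{-R(\im t-\im t')/2}$, which is at most $1$ on $U$. At each point
of $V$, either $\tilde a=0$ or this modulus is at most $e^{-\sqrt R/2}$. Stokes' formula gives
$\int_{\Gamma_0}\omega=\int_Cd\omega+\int_{C'}\omega$, and the bound follows.
\end{proof}

\begin{Par}\label{scales}\textsc{Scales.}
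Fix $0<\eps<1/10$. For small $\delta>0$ put
$$
R=\delta^{-\eps},\qquad \Sigma=\{R^{-i}:0\le i\le\lceil1/\eps\rceil\}.
$$
Thus $\Sigma$ has a bounded number of elements, and the least of them lies between $\delta^2$
and $\delta$. For $\rho\in\Sigma$ let
$$
Z_\rho=\{z\in\bC^d:|\nabla P(z)|\le R/\rho\}.
$$
The {\it stationary set} $S(P)$ consists of those $x\in B(1)$ such that for every
$\rho\in\Sigma$ there is a point $z$ with
\begin{equation}\label{shadow}
z\in Z_\rho,\qquad |z-x|\le\rho,\qquad |P(z)-P(x)|\le R.
\end{equation}
It is semialgebraic of bounded complexity.
\end{Par}

\begin{Proposition}\label{local}
There is $m=m(d,k,\eps)\ge1$ such that for small $\delta$, all $P$ with $\|P\|\le\delta^{-2k}$,
and all smooth $\chi$ supported in $B(1)$,
$$
|I(P,\chi)|\le\int_{S(P)}|\chi|+O(\delta^2\|\chi\|_{C^m}).
$$
\end{Proposition}

\begin{proof}
For $\rho\in\Sigma$, call $(x/\rho,t/R)$ the $\rho$-coordinates of $(x,t)\in\bC^{d+1}$, and
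measure $\rho$-distance in these coordinates. Let $\hat Z_\rho$ be the graph of $P$ over
$Z_\rho$. By mollifying we find $\theta_\rho:\bC^{d+1}\to[0,1]$, with bounded derivatives in
$\rho$-coordinates, which equals $1$ within $\rho$-distance $1/2$ of $\hat Z_\rho$ and vanishes
beyond $\rho$-distance $1$. Evaluate the identity
$$
1=\prod_\rho\theta_\rho+\sum_\rho(1-\theta_\rho)\prod_{\rho'>\rho}\theta_{\rho'}
$$
at $(x,P(x))$ and insert it in $I(P,\chi)$. On $B(1)$ the first term vanishes outside $S(P)$.

In the term indexed by $\rho$, the amplitude has $C^m$ norm $O_m(\|\chi\|_{C^m})$ in
$\rho$-coordinates. Decompose it by a standard partition of unity into pieces supported in balls
of $\rho$-radius $1/10$. Only $O(\delta^{-4d-4k})$ of the balls meet the graph of $P$ over
$B(1)$. If a piece is non-zero, the concentric ball of twice the radius misses $\hat Z_\rho$. So
if the centre is $(x_0,t_0)$, then \eqref{nonstat} applies to $Q(x)=P(x_0+\rho x/10)-t_0$, with
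$R/10$ in place of $R$. It remains to choose $m$ with $\eps(m-1)/2\ge4d+4k+2$.
\end{proof}

\section{Critical values as coordinates}\label{sec:det}

We keep the notation \eqref{scales}. By \eqref{sa:yg}, the set $Z_1\cap B(2)$ is covered by a
bounded number of charts with bounded first derivatives. Along each of them $P$ varies by $O(R)$.
So there is $C_0=C_0(d,k)$ such that
\begin{equation}\label{discs}
P(Z_1\cap B(2))\ \text{ is covered by $C_0$ discs of radius $C_0R$.}
\end{equation}

\begin{Definition}
A linear functional on $\cP$ is {\it admissible} for $P$ if it has the form
$\ell(f)=\rho\,(f(z)-f(z'))$, where
$$
\rho\in\Sigma,\qquad z,z'\in Z_\rho\cap B(2),\qquad |P(z)-P(z')|\le(2C_0+4)R.
$$
Put
$$
\|f\|_P=\sup_\ell|\ell(f)|,\qquad \Delta(P)=\sup_{\ell_1,\dots,\ell_N}|\det(\ell_1,\dots,\ell_N)|.
$$
The suprema are over admissible functionals, and the determinant is taken in the monomial basis.
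\end{Definition}

\begin{Proposition}\label{key}
For $\gamma>0$ we have $\vol\{P:\Delta(P)>\gamma\}\ll R^{2N}\gamma^{-2}$.
\end{Proposition}

\begin{proof}
It is enough to fix $\rho_1,\dots,\rho_N\in\Sigma$ and bound the volume of the set $\Omega$ of
those $P$ which have admissible functionals $\ell_j(f)=\rho_j(f(z_j)-f(z_j'))$ with
$|\det(\ell_j)|>\gamma$. By \eqref{sa:basic} we can choose $z_j,z_j'$ as semialgebraic functions
of $P\in\Omega$ of bounded complexity. After removing a null set, $\Omega$ is open and these
functions are $C^1$. Put
$$
u_j=\frac{\rho_j}{R}\big(P(z_j)-P(z_j')\big),\qquad
\zeta_j=\frac{\rho_j}{R}\nabla P(z_j),\qquad \zeta_j'=\frac{\rho_j}{R}\nabla P(z_j').
$$
The map $\Psi=(u_j,z_j,z_j',\zeta_j,\zeta_j')_j$ sends $\Omega$ into a fixed bounded set. On the
target consider the $1$-forms
$$
\omega_j=du_j-\zeta_j\cdot dz_j+\zeta_j'\cdot dz_j'.
$$
When we pull back $\omega_j$, the derivatives of $z_j$ and $z_j'$ cancel. What remains is the
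functional $R^{-1}\ell_j$ on the tangent space $\cP$. So for
$\omega=\omega_1\wedge\dots\wedge\omega_N$, the density of $\Psi^*(\omega\wedge\bar\omega)$ is
$\gg R^{-2N}\gamma^2$ in absolute value. Since $\omega$ has bounded coefficients, $\Psi$ is an
immersion with Jacobian $\gg R^{-2N}\gamma^2$. Its fibres are discrete, so have bounded
cardinality. Its image has bounded $2N$-dimensional measure by \eqref{sa:vol}. Now apply the area
formula.
\end{proof}

To use \eqref{key} we need a lower bound for $\Delta(P)$.

\begin{Par}\textsc{Heavy caps.}
Let $L$ be a large number, to be fixed in \S\ref{sec:scale}. From now on $\delta$ is small in
terms of $L$ and $\eps$. Cover $B(1)$ by $O(L^{2d})$ balls of radius $1/L$, which we call
{\it caps}. A cap $\tau$ is {\it heavy} for $P$ if $\vol(S(P)\cap\tau)\ge\delta L^{-2d-1}$.
\end{Par}

\begin{Lemma}\label{chart}
For each heavy cap $\tau$ there are a point $x\in\tau\cap B(1)$, vectors $v_1,\dots,v_d\in\bC^d$,
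and germs at $0$ of $C^k$ maps $z_\rho:\bR^d\to\bC^d$, for $\rho\in\Sigma$, as follows.
\begin{enumerate}
\item Let $F_j=\langle v_1,\dots,v_j\rangle_\bC$, and let $r_j$ be the distance from $v_j$ to
$F_{j-1}$. Then $1\gg r_1\ge\dots\ge r_d$ and $(r_1\cdots r_d)^2\gg_L\delta$. The least singular
value of the matrix $(v_1,\dots,v_j)$ is $\gg r_j$.
\item $|z_\rho(0)-x|\le\rho$ and $|\partial_jz_\rho(0)-v_j|\ll\rho$.
\item $\rho\,|\partial^\beta(f\circ z_\rho)(0)|\ll\|f\|_P$ for $f\in\cP$ and $1\le|\beta|\le k$.
\item $\rho\,|f(z_\rho(0))-f(z_{\rho'}(0))|\le\|f\|_P$ for $f\in\cP$ and $\rho\le\rho'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose semialgebraic functions $z_\rho(x)$ on $S(P)\cap\tau$, of bounded complexity, satisfying
\eqref{shadow}. For one of the discs in \eqref{discs}, the set $S'$ of those $x$ for which
$P(z_1(x))$ lies in that disc has volume $\gg_L\delta$. Fix $z_*\in z_1(S')$. For $x\in S'$ and
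$\rho\le\rho'$ the functionals
$$
\rho\,\big(f(z_\rho(x))-f(z_*)\big),\qquad \rho\,\big(f(z_\rho(x))-f(z_{\rho'}(x))\big)
$$
are admissible. This will give (4).

Let $f_1,f_2,\dots$ represent an Auerbach basis of $\cP$ modulo the kernel of $\|\cdot\|_P$. Thus
$\|f_\nu\|_P=1$, and modulo the kernel every $f$ equals $\sum c_\nu f_\nu$ with
$|c_\nu|\le\|f\|_P$. If $f$ is in the kernel, then $f\circ z_\rho$ is constant on $S'$. Apply
\eqref{sa:yg} to the bounded $2d$-dimensional set of all points
$$
\Big(x,\ \rho^{-1}(z_\rho(x)-x),\ \rho\,\big(f_\nu(z_\rho(x))-f_\nu(z_*)\big)\Big)_{\rho,\nu},
\qquad x\in S'.
$$
We get a bounded number of charts, in which all these coordinates are functions of
$u\in(0,1)^{2d}$ with bounded $C^k$ norm. The maps $x(u)$ cover $S'$, so at some point of some
chart the real Jacobian of $x(u)$ is $\gg_L\delta$. Take this point as origin, and put
$v_j=\partial_jx(0)$ for $1\le j\le2d$.

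Order the variables so that, for $j\le d$, the vector $v_j$ is the one farthest from $F_{j-1}$.
In a unitary basis adapted to the flag $(F_j)$, the $j$-th coordinate of each of the $2d$ vectors
is at most $r_j$ in modulus. So the real Jacobian is $\ll(r_1\cdots r_d)^2$. Moreover
$(v_1,\dots,v_j)$ is the product of $\operatorname{diag}(r_1,\dots,r_j)$ and a unipotent
triangular matrix with entries of modulus at most $1$. This proves (1). Restrict the maps
$z_\rho(x(u))$ to the first $d$ variables. Then (2) and (3) follow from the bounds on the chart.
\end{proof}

\begin{Definition}\label{broad}
Make a choice of the data \eqref{chart} for each heavy cap. Let $\rho_j$ be the largest element of
$\Sigma$ which does not exceed $r_j/R$. It exists since $r_j\gg_L\delta^{1/2}$. We have
$\rho_1\ge\dots\ge\rho_d$ and
\begin{equation}\label{rho}
r_j/R^2\le\rho_j\le r_j/R,\qquad (\rho_1\cdots\rho_d)^2\gg_L\delta R^{-4d}.
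\end{equation}
Call $(\rho_1,\dots,\rho_d)$ the {\it type} of the cap.

We say that $P$ is {\it broad} if there are heavy caps $\tau_0,\dots,\tau_d$ of the same type,
with points $x_j$ and flags $F^j_\bullet$, such that for each $l\ge1$ the point $x_l$ is at
distance at least $1/L$ from each of the complex affine subspaces
\begin{align}
&x_j+F^j_j+\langle x_i-x_j:\ j<i<l\rangle &&(0\le j<l),\label{tr1}\\
&x_{j+1}+F^j_{j+1}+\langle x_i-x_{j+1}:\ j+1<i<l\rangle &&(0\le j<l-1).\label{tr2}
\end{align}
Note that these subspaces have dimension less than $l$, and that they depend only on
$\tau_0,\dots,\tau_{l-1}$.
\end{Definition}

\begin{Proposition}\label{simplex}
If $P$ is broad, then $\Delta(P)^2\gg_L(\delta R^{-4d})^{K+1}$.
\end{Proposition}

\begin{proof}
In this proof constants may depend on $L$. A functional bounded by $\|\cdot\|_P$ lies in the closed
absolutely convex hull of the admissible ones, and the determinant is multilinear. So by
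\eqref{rho} it suffices to find $N$ functionals, each $O(\|\cdot\|_P)$, whose determinant is
$\gg(\rho_1\cdots\rho_d)^{K+1}$ in modulus.

Let $z^j_\rho$ be the germs attached to $\tau_j$. Put
$$
b_j=z^j_{\rho_j}(0)\quad(1\le j\le d),\qquad
b_j'=z^j_{\rho_{j+1}}(0)\quad(0\le j<d),\qquad b_0=b_0'.
$$
These points are within $O(1/R)$ of $x_j$. By \eqref{tr1} with $j=0$, the simplex
$b_0,\dots,b_d$ is uniformly non-degenerate. Let $\xi_0,\dots,\xi_d$ be its barycentric
coordinates. The kernel of
$$
\pi_j=(d\xi_0,\dots,d\xi_{j-1}):\bC^d\to\bC^j
$$
is spanned by the vectors $b_l-b_j$ with $l>j$. So by \eqref{tr1} and \eqref{tr2}, the restriction
of $\pi_j$ to $F^j_j$ and that of $\pi_{j+1}$ to $F^j_{j+1}$ have bounded inverses. Consider the
square matrices
$$
M_j=\big(\pi_j\,\partial_iz^j_{\rho_j}(0)\big)_{i\le j},\qquad
M_j'=\big(\pi_{j+1}\,\partial_iz^j_{\rho_{j+1}}(0)\big)_{i\le j+1}.
$$
By \eqref{rho}, the error in \eqref{chart}(2) is smaller by a factor $O(1/R)$ than the relevant
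least singular value in \eqref{chart}(1). Hence
\begin{equation}\label{matrices}
|\det M_j|\gg\rho_1\cdots\rho_j,\qquad \|(M_j')^{-1}\|\ll\rho_{j+1}^{-1}.
\end{equation}

For $0\le j<d$, let $W_j$ be the space of forms of degree $k$ in $\xi_0,\dots,\xi_j$. These vanish
at $b_d$, so $W_j$ embeds in $\cP$. Put $W_{-1}=0$ and $W_d=\cP$. We construct one block of
functionals for each $j=0,\dots,d$.

First, block $j$ contains the $D(j,k-1)-1$ functionals
$$
f\mapsto\rho_j\,\partial^\beta(f\circ z^j_{\rho_j})(0),\qquad
\beta\in\bZ_{\ge0}^j,\quad 1\le|\beta|\le k-1.
$$
There are none if $j=0$. They are $O(\|f\|_P)$ by \eqref{chart}(3).

Second, let $j<d$ and $f=G(\xi_0,\dots,\xi_j)\in W_j$. By \eqref{chart}(3) for $z^j_{\rho_{j+1}}$
and by \eqref{matrices}, the gradient of $G$ at $(\xi_0,\dots,\xi_j)(b_j')$ is
$O(\rho_{j+1}^{-2}\|f\|_P)$. By Euler's identity the same bound holds for $f(b_j')$, and by
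\eqref{chart}(4) for $f(b_j)$. So by the Hahn--Banach theorem the functional
$f\mapsto\rho_{j+1}^2f(b_j)$ on $W_j$ has an extension to $\cP$ which is $O(\|f\|_P)$. We add this
extension to block $j$.

Elements of $W_{j-1}$ vanish to order $k$ at $b_j$, so block $j$ vanishes on $W_{j-1}$. Our
determinant is therefore comparable to the product of the determinants of the blocks on the
quotients $W_j/W_{j-1}$, computed in the bases of monomials in the $\xi_i$. A class in
$W_j/W_{j-1}$ is represented by
$$
f=\xi_j^k\,g(\xi_0/\xi_j,\dots,\xi_{j-1}/\xi_j),\qquad\deg g\le k-1,
$$
where for $j=d$ we normalize by $g(0)=0$. Since $\xi_j(b_j)=1$, the map from $g$ to the
$(k-1)$-jet of $f\circ z^j_{\rho_j}$ in the first $j$ variables is triangular with respect to
degree, with diagonal blocks $\Sym^iM_j$. Its determinant is $(\det M_j)^{K(j,k-1)}$.

Altogether the determinant is
$$
\gg\prod_{j=1}^d\rho_j^{D(j,k-1)-1}\,\rho_j^2\,(\rho_1\cdots\rho_j)^{K(j,k-1)}.
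$$
The exponent of $\rho_i$ is $1+D(i,k-1)+\sum_{j=i}^dK(j,k-1)$. By \eqref{pascal} we have
$D(i,k-1)=K(i-1,k)$ and $K(j,k-1)=K(j,k)-K(j-1,k)$, so the exponent is $K+1$.
\end{proof}

Combining \eqref{key} and \eqref{simplex}, and putting $C_1=2N+4d(K+1)$, we obtain:

\begin{Corollary}\label{broadvol}
The broad polynomials lie in a set of volume $O_L(\delta^{-K-1-C_1\eps})$.
\end{Corollary}

\section{Rescaling}\label{sec:scale}

Here we prove \eqref{level}. Let $m$ be as in \eqref{local}. Let $I^*(P)$ be the supremum of
$|I(P,\chi)|$ over smooth $\chi$ supported in $B(1)$ with $\|\chi\|_{C^m}\le1$, and put
$$
\mu(\delta)=\vol\{P:I^*(P)>\delta\}.
$$
Van der Corput's estimate \cite[Chapter VIII]{St} gives $I^*(P)\ll\min(1,\|P\|^{-1/k})$. So
$\mu(\delta)$ is finite and vanishes for large $\delta$. Also, if $\delta$ is small and
$I^*(P)>\delta$, then \eqref{local} applies to $P$.

\begin{Lemma}\label{recursion}
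There is $C_2$, independent of $L$, such that if $L$ is large and $\delta\le\delta_0(L)$, then
$$
\mu(\delta)\le O_L(\delta^{-K-1-C_1\eps})+C_2\sum_vv^{-K-d}\,\mu\Big(\frac{\delta}{C_2v}\Big).
$$
The sum is over the integer powers $v$ of $2$ with $v\le C_2L^{-2}$.
\end{Lemma}

\begin{proof}
The first term accounts for broad $P$. Suppose that $P$ is not broad, and that
$|I(P,\chi)|>\delta$ with $\|\chi\|_{C^m}\le1$. For each type, try to choose
$\tau_0,\tau_1,\dots$ one after another as in \eqref{broad}. The attempt fails, so the points
attached to all heavy caps of this type lie within $1/L$ of a union of $2d$ hyperplanes. The number
of types is bounded. Hence there are complex affine functions $\lambda_1,\dots,\lambda_M$, with
linear parts $\lambda_i'$ of norm $1$ and with $M$ bounded independently of $L$, such that each
heavy cap lies in one of the slabs $|\lambda_i|\le3/L$.

Fix a smooth $\psi:\bC\to[0,1]$ which equals $1$ on $B(3)$ and is supported in $B(4)$. Put
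$\psi_i=\psi(L\lambda_i)$. The function $\chi\prod(1-\psi_i)$ vanishes on the heavy caps, so
\eqref{local} gives
$$
\Big|I\Big(P,\chi\prod(1-\psi_i)\Big)\Big|\le O(\delta/L)+O_L(\delta^2)\le\delta/2.
$$
Expanding the product, we find a non-empty set $J$ such that $\chi_J=\chi\prod_{i\in J}\psi_i$
satisfies $|I(P,\chi_J)|>2^{-M-1}\delta$.

Let $b$ be a point in the support of $\chi_J$. Let $T$ be a complex linear map taking $B(1)$ onto
the ellipsoid
$$
|x|^2+L^2\sum_{i\in J}|\lambda_i'(x)|^2\le(4+16M)^2,
$$
and put $g(x)=b+Tx$. Then $\|T\|\ll1$, and $|\det T|^2\asymp v$ for a power $v$ of $2$ with
$v\ll L^{-2}$. The function $\chi_J\circ g$ is supported in $B(1/2)$ and has $C^m$ norm $O(1)$.
None of these constants depends on $L$.

Next we count the possible $g$. The left Haar measure of the complex affine group is
$|\det T|^{-2(d+1)}\,dT\,db$. The bounded matrices with $|\det T|^2\ll v$ have Lebesgue measure
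$O(v)$. Indeed $|\det T|=s_1\cdots s_d$, where $s_j$ is the distance from the $j$-th column to the
span of the earlier ones, and the joint density of the $s_j$ is $O(\prod s_j^{2(d-j)+1})$. So the
bounded $g$ with $|\det T|^2\asymp v$ form a set of Haar measure $O(v^{-d})$. Let $\mathcal N$ be a
fixed compact neighbourhood of the identity whose elements map $B(1/2)$ into $B(1)$. By the usual
packing argument, our $g$ lie in $O(v^{-d})$ sets $g_\nu\mathcal N$, where the $g_\nu$ do not
depend on $P$.

If $g\in g_\nu\mathcal N$, then $\chi_J\circ g_\nu$ is supported in $B(1)$ and has bounded $C^m$
norm. Changing variables, we get $I^*(P\circ g_\nu)\gg\delta/v$. Finally, the linear map
$P\mapsto P\circ g_\nu$ of $\cP$ has determinant $(\det g_\nu)^K$, so it multiplies volumes by a
factor $\asymp v^K$.
\end{proof}

\begin{proof}[Proof of \eqref{level}]
As $\eps$ is arbitrary, it suffices to show that $\mu(\delta)\ll\delta^{-s}$ for
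$s=K+d+C_1\eps$. Fix $L$ so large that in \eqref{recursion} we have $C_2v\le1/2$ for all $v$, and
$C_2^{1+s}\sum_vv^{C_1\eps}\le1/2$. If $A$ is large, then $\mu(\delta)\le A\delta^{-s}$ for
$\delta\ge\delta_0(L)$. Suppose that $\delta<\delta_0(L)$ and that this bound is known for all
arguments $\ge2\delta$. Then \eqref{recursion} gives
$\mu(\delta)\le(O_L(1)+A/2)\delta^{-s}\le A\delta^{-s}$. We conclude by induction on
$\lfloor\log_2(1/\delta)\rfloor$.
\end{proof}

\section{Singularities of $X_h$}\label{sec:sing}

\begin{Par}\textsc{Numerical data.}
Put $n=2hd$, and let $\fa$ be the ideal generated by the $\Phi_\alpha$. Choose over $\bQ$ a
projective log resolution $\pi:Y\to\bA^n$ of $\fa$ which is an isomorphism off $X_h$. Over $\bC$
write
$$
\fa\,\mathcal O_Y=\mathcal O_Y\Big(-\sum b_iE_i\Big),\qquad K_{Y/\bA^n}=\sum(a_i-1)E_i,
$$
with $E_i$ irreducible and $b_i\ge1$. We consider two conditions:
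\begin{itemize}
\item[(LC)] $a_i\ge Nb_i$ for all $i$. That is, $(\bA^n,\fa^N)$ is log canonical.
\item[(RS)] (LC) holds, with equality for exactly one $i$. This $E_i$ maps onto $X_h$, and $X_h$ is
generically smooth of codimension $N$.
\end{itemize}
By Musta\c t\u a's criterion for complete intersections \cite[Theorem 2.1]{Mu}, (RS) holds if and
only if $X_h$ is an integral variety over $\bC$ of codimension $N$ with canonical, or equivalently
rational, singularities. Since $X_h$ is a cone, it is integral as soon as it is normal.
\end{Par}

\begin{Proposition}\label{lcrs}
If $2h\ge K+d$ then {\rm(LC)} holds. If $2h\ge K+d+1$ then {\rm(RS)} holds.
\end{Proposition}

\begin{proof}
Take $\chi\ge0$ with $\chi(0)>0$. Let $\nu$ be the image under $\Phi:\bC^n\to\bC^N$ of the measure
with density $\prod\chi(x_i)\chi(y_i)$. Its Fourier transform is $|I(P,\chi)|^{2h}$, so
$$
\nu(B(\eta))\ll\eta^{2N}\int_{\|P\|\le1/\eta}|I(P,\chi)|^{2h}\,d\vol(P)\qquad(0<\eta<1).
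$$
By \eqref{level}, the integral is $O(\eta^{-\eps})$ for every $\eps>0$ in the first case, and
$O(1)$ in the second. The $\Phi_\alpha$ are homogeneous. So in any fixed bounded subset of $\bC^n$,
the set $\{|\Phi|\le\eta\}$ has volume $O(\eta^{2N-\eps})$, respectively $O(\eta^{2N})$.

Now compute this volume in local coordinates on $Y$. A neighbourhood of a general point of $E_i$
contributes $\gg\eta^{2a_i/b_i}$. This proves (LC). Call $E_i$ {\it critical} if $a_i=Nb_i$. If two
critical divisors meet, a neighbourhood of a general point of their intersection contributes
$\gg\eta^{2N}\log(1/\eta)$. So in the second case, which we now assume, the critical divisors are
disjoint. By the Koll\'ar--Shokurov theorem \cite[Theorem 5.48]{KM}, their union is connected in a
neighbourhood of each fibre of $\pi$. Thus each fibre meets at most one of them.

Let $V$ be an irreducible component of $X_h$, so $\codim V\le N$. The valuation $\ord_V$ has log
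discrepancy $\codim V$, and $\ord_V\fa\ge1$. By (LC), $\codim V=N$ and $\ord_V$ is a log canonical
place. Its centre on $Y$ lies in a critical divisor, which must map onto $V$. All components contain
the origin, so $X_h$ is irreducible. Any other critical divisor would share a fibre with this one, so
there is no other. Finally, if $\fa$ were not the maximal ideal at the generic point of $X_h$, it
would lie in $(t_1,\dots,t_{N-1},t_N^2)$ for some regular parameters $t_i$. That ideal has log
canonical threshold $N-1/2$, contrary to (LC).
\end{proof}

\begin{Proposition}\label{padic}
If {\rm(LC)} holds, then $A_{2h}(p^m)\ll m^n$ for all primes $p$ and all $m\ge1$. If {\rm(RS)}
holds, then
$$
\sum_{m\ge2}A_{2h}(p^m)\ll1/p.
$$
\end{Proposition}

\begin{proof}
By orthogonality,
\begin{equation}\label{density}
V_m:=\sum_{j=0}^mA_{2h}(p^j)=p^{mN}\vol\{x\in\bZ_p^n:\Phi(x)\equiv0\bmod p^m\}.
\end{equation}
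For all but finitely many $p$ the resolution has good reduction, and we compute as in \cite{De}.
Let $\bar y\in Y(\bF_p)$ lie on the $E_i$ with $i\in J$ and on no others. For given $J$ there are
$O(p^{n-|J|})$ such points. The residue disc of $\bar y$ has coordinates $y\in(p\bZ_p)^n$ in which
$|\Phi\circ\pi|=\prod_J|y_i|^{b_i}$, and in which the Jacobian of $\pi$ has absolute value
$\prod_J|y_i|^{a_i-1}$. Put $e_i=a_i-Nb_i\ge0$. Then these discs together contribute to $V_m$ at most
a constant times
\begin{equation}\label{cone}
\sum_{r\ge m}p^{-N(r-m)}\sum_{\substack{l\in\bZ_{\ge1}^J\\ \sum l_ib_i=r}}p^{-\sum l_ie_i}.
\end{equation}
The inner sum has at most $r^n$ terms. So $V_m\ll m^n$, which gives the first assertion.

Assume (RS). At most one $e_i$ vanishes, so $l$ is determined by $r$ and the $l_i$ with $e_i>0$.
Hence \eqref{cone} is $O(1)$, and it is $O(1/p)$ if $e_i>0$ for some $i\in J$. By Hensel's lemma, a
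point of $X_h(\bF_p)$ at which $d\Phi$ has rank $N$ contributes the same amount to $V_m$ for all
$m\ge1$. So $V_m-V_1$ is at most the contribution to $V_m$ of those $\bar y$ which lie over the locus
where the rank drops. This locus pulls back to a proper closed subset of the critical divisor, which
has $O(p^{n-2})$ points rather than $O(p^{n-1})$. Thus every $J$ contributes $O(1/p)$, and
$V_m-V_1\ll1/p$.

For each of the remaining primes, cover the compact set $\pi^{-1}(\bZ_p^n)\subset Y(\bQ_p)$ by
finitely many charts in which the same formulas hold up to constant factors. The same sums give
$V_m\ll m^n$, respectively $V_m\ll1$. As there are only finitely many such primes, this suffices.
\end{proof}

\section{Critical loci}\label{sec:crit}

For prime moduli we only need to know that $X_h$ has the expected dimension, but we need this for a
smaller $h$ than \eqref{lcrs} provides.

\begin{Proposition}\label{flat}
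There is $h$ with $2h\le\sigma_0-2$ such that $\dim X_h=2hd-N$.
\end{Proposition}

Let $e(d,c)$ be the dimension of the set of $P\in\cP$ whose critical locus $\Crit P\subset\bC^d$ has
an irreducible component of codimension $c$. Thus $e(d,0)=0$.

\begin{Lemma}\label{crit}
If $d\ge2$ and $k\ge3$, then $2e(d,c)\le c\,(K+d-2)$.
\end{Lemma}

\begin{proof}
We use induction on $d$. If $c=d$, then $e(d,c)\le N<(d+1)K/k\le dK/2$. So let $0<c<d$, and put
$v=d-c$. Take an irreducible family of pairs $(P,V)$, generically finite over its image in $\cP$,
where $V$ is a component of $\Crit P$ of dimension $v$. Let $e$ be the dimension of the family.

Suppose first that the general $V$ lies in no hyperplane. The polynomial $P$ has a constant value on
$V$. Since $\nabla P$ vanishes on $V$, the derivative of this value along a tangent vector $\dot P$ to
the family equals $\dot P(x)$ for general $x\in V$. So $\dot P$ is constant on $V$. Hence $e$ is at
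most the dimension of the space of polynomials of degree $\le k$ which vanish on $V$. The Hilbert
function of the projective closure of $V$ satisfies the classical bound
$$
H_V(k)\ge D(v,k)+cD(v,k-1).
$$
(Use $H_V(k)-H_V(k-1)\ge H_{V\cap\Pi}(k)$ for general hyperplanes $\Pi$, and the fact that the
general zero-dimensional linear section spans a $\mathbb P^c$.) So $e$ is at most the number of
monomials of degree $\le k$ which have degree at least $2$ in the last $c$ variables. The degrees of
all monomials in these variables add up to $cK$. Hence $2e\le cK$.

Now suppose that $V$ lies in a hyperplane. The hyperplane depends on $d$ parameters. In coordinates in
which it is $y=0$, write $P=P_0+yQ$, with $P_0$ independent of $y$. Then $V$ is a component of
$\Crit P_0\cap\{Q=0\}$ inside the hyperplane.

If $c=1$, then $P_0$ is constant and $y$ divides $Q$, so $e\le d+D(d,k-2)$. This suffices, because
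$$
K\ge D(d,k-1)+D(d,k-2)+1,\qquad D(d,k-1)-D(d,k-2)\ge\binom{d+1}2\ge d+1.
$$

Let $c\ge2$. Then $d\ge3$, so the inductive hypothesis applies to $P_0$. Choose a component $V_0$ of
$\Crit P_0$ containing $V$. Its codimension in the hyperplane is $c-2$ or $c-1$. In the first case
$$
e\le d+e(d-1,c-2)+D(d,k-1),
$$
and we are done because $D(d,k-1)\le K-2$. In the second case $V=V_0$, so $e\le d+e(d-1,c-1)+q$. Here
$q=D(d,k-1)-D(v,k-1)$ bounds the dimension of the space of $Q$ which vanish on $V$. By \eqref{pascal}
we have both
$$
q\le K(d-1,k)-v-1\qquad\text{and}\qquad q\le cD(d,k-2)\le cK(d,k-1)-c.
$$
Using each bound once, we get
\begin{align*}
2e&\le2d+(c-1)\big(K(d-1,k)+d-3\big)+K(d-1,k)+cK(d,k-1)-d-1\\
&=cK+c(d-3)+2\ \le\ c\,(K+d-2).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of \eqref{flat}]
We can find $h$ such that $2h\le\sigma_0-2$ and $e(d,c)\le hc$ for all $c$:
\begin{itemize}
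\item If $d\ge2$ and $k\ge3$, take $h=\lceil(K+d-2)/2\rceil$ and use \eqref{crit}.
\item If $d=1$ and $k\ge3$, take $h=k$. Then $e(1,1)\le N=k$ and $2k\le K=\sigma_0-2$.
\item If $k=2$, take $h=d+1$. A polynomial counted by $e(d,c)$ is a quadratic form in $c$ affine
functions, so $e(d,c)\le c(d+1-c)+c(c+1)/2\le c(d+1)$.
\end{itemize}
Substitute $x_i=y_i+tw_i$ in \eqref{system} and divide the equations by $t$. We get a family of cones
in the variables $(y,w)$, isomorphic to $X_h$ for $t\ne0$. So $\dim X_h$ is at most the dimension of
the special fibre
$$
X'=\Big\{(y,w):\sum_{i=1}^hw_i\cdot\nabla P(y_i)=0\ \text{ for all }P\in\cP\Big\}.
$$
Compare this with $X''=\{(y,P):\nabla P(y_i)=0\text{ for all }i\}$. The fibres of $X'$ and $X''$ over
$y$ are the kernels of an $N\times hd$ matrix and of its transpose. So $\dim X'=hd-N+\dim X''$.
Projecting $X''$ to $\cP$ gives
$$
\dim X''\le\max_c\big(e(d,c)+h(d-c)\big)\le hd.
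$$
Thus $\dim X_h\le2hd-N$. The opposite inequality holds because there are $N$ equations.
\end{proof}

\section{The Euler product}\label{sec:euler}

By the Chinese remainder theorem $A_\sigma$ is multiplicative. So $\fS(\sigma)$ converges if and only
if $\sum_p\sum_{m\ge1}A_\sigma(p^m)$ does.

\begin{Par}\label{point}\textsc{Two elementary bounds.}
Let $p>k$ and $p\nmid a$, and put $F=\sum a_\alpha x^\alpha$. After a linear change of variables, $F$
modulo $p$ has positive degree and constant leading coefficient as a polynomial in $x_d$. So Weil's
bound gives $|E(p,a)|\ll p^{-1/2}$. If $m\ge2$, a residue class modulo $p$ on which
$\nabla F\not\equiv0\bmod p$ contributes zero to $E(p^m,a)$. There are $O(p^{d-1})$ other classes, so
$|E(p^m,a)|\ll1/p$. By enlarging the constants, both bounds hold for all primes.
\end{Par}

\begin{Proposition}\label{upper}
If $\sigma>\sigma_0$, then
$$
A_\sigma(p)\ll p^{-1-(\sigma-\sigma_0)/2},\qquad\sum_{m\ge2}A_\sigma(p^m)\ll p^{K+d-\sigma}.
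$$
\end{Proposition}

\begin{proof}
Take $h$ as in \eqref{flat}. Then $X_h$ has $O(p^{2hd-N})$ points over $\bF_p$, so $A_{2h}(p)\ll1$ by
\eqref{density}. By \eqref{point}, $A_\sigma(p)\ll p^{-(\sigma-2h)/2}$, which gives the first bound.

For the second, note that $\sigma_0\ge K+d+1$ in all cases, since $K=d+2$ when $k=2$. Now let $2h$ be
whichever of $K+d$ and $K+d+1$ is even. If $2h=K+d+1$, then \eqref{lcrs}, \eqref{padic} and
\eqref{point} give
$$
\sum_{m\ge2}A_\sigma(p^m)\ll p^{-(\sigma-2h)}\sum_{m\ge2}A_{2h}(p^m)\ll p^{K+d-\sigma}.
$$
If $2h=K+d$, we also use \eqref{chub}, and get
$$
\sum_{m\ge2}A_\sigma(p^m)\ll\sum_{m\ge2}m^{2hd}\big(m^{d-1}p^{-\max(1,m/k)}\big)^{\sigma-2h}
\ll p^{K+d-\sigma}.\qedhere
$$
\end{proof}

\begin{Lemma}\label{lower}
Let $p>k$ and $\sigma>0$. Then $A_\sigma(p^k)\ge(1-1/p)\,p^{K+d-\sigma}$. If $k=2$, then also
$A_\sigma(p)\ge(p-1)\,p^{d-\sigma/2}$.
\end{Lemma}

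\begin{proof}
Let $y=x_d+c_0+c_1x_1+\dots+c_{d-1}x_{d-1}$ with $0\le c_i<p$. Consider
$$
F=\sum_{j=1}^kp^{k-j}\,y^j\,Q_j(x_1,\dots,x_{d-1})\pmod{p^k},
$$
where $Q_j$ has degree at most $k-j$ and coefficients modulo $p^j$, and the constant $Q_k$ is prime to
$p$. Since $\sum_jjD(d-1,k-j)=K$, there are $(1-1/p)p^{K+d}$ choices. They are distinct modulo
constants: the derivative $\partial F/\partial x_d\equiv kQ_ky^{k-1}\bmod p$ determines $y$, and then
the expansion in powers of $y$ determines the $Q_j$.

On the residue classes where $p\mid y$ we have $F\equiv0\bmod p^k$. On the others
$\nabla F\not\equiv0\bmod p$, so they contribute zero. Thus each $F$ gives $|E|=1/p$, which proves the
first bound.

For the second, take $c_0=0$ and use the $(p-1)p^d$ polynomials $ay^2+by$ modulo $p$ with $a\ne0$.
These give Gauss sums, with $|E|=p^{-1/2}$.
\end{proof}

\begin{proof}[Proof of \eqref{main}]
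If $\sigma>\sigma_0$, both bounds in \eqref{upper} are summable over $p$. By \eqref{lower} and the
divergence of $\sum1/p$, the series diverges for $\sigma\le K+d+1$, and when $k=2$ it diverges for
$\sigma\le2d+4$.
\end{proof}

\begin{proof}[Proof of \eqref{rational}]
If $2h\ge K+d+1$, apply \eqref{lcrs}. Conversely, if $X_h$ has codimension $N$ and rational
singularities, then (RS) holds. So $A_{2h}(p^k)\ll1/p$ by \eqref{padic}, and \eqref{lower} forces
$2h\ge K+d+1$.
\end{proof}

\section{Semialgebraic sets of bounded complexity}\label{sec:sa}

A semialgebraic set has {\it bounded complexity} if the dimension of the ambient space, and the number
and degrees of the polynomials which define it, are bounded in terms of $d,k,\eps$. The coefficients are
arbitrary. A map has bounded complexity if its graph does. All bounds below depend only on the
complexity.

\begin{Par}\label{sa:basic}\textsc{Elimination and choice \cite{BCR}.}
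Boolean operations and projections preserve bounded complexity. A surjective map of bounded complexity
has a section of bounded complexity. A map of bounded complexity on a subset of $\bR^n$ is $C^1$ on an
open subset, again of bounded complexity, whose complement in the domain has dimension less than $n$. A
set of bounded complexity has a bounded number of connected components.
\end{Par}

\begin{Par}\label{sa:vol}\textsc{Volume \cite[Chapter 5]{YC}.}
A set of bounded complexity and dimension at most $l$, contained in a ball of bounded radius, has bounded
$l$-dimensional Hausdorff measure.
\end{Par}

\begin{Par}\label{sa:tri}\textsc{Triangulation \cite[Chapter 9]{BCR}.}
A compact set of bounded complexity has a semialgebraic triangulation, compatible with a bounded number
of given subsets of bounded complexity, in which the number of simplices and their complexity are bounded.
This follows from the triangulation theorem together with Hardt's triviality theorem. Stokes' formula
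holds for smooth forms on compact semialgebraic chains \cite{Pa}.
\end{Par}

\begin{Par}\label{sa:yg}\textsc{The Yomdin--Gromov lemma \cite{Bu}.}
A set of bounded complexity and dimension at most $l$, contained in a ball of bounded radius, is the
union of the images of a bounded number of $C^k$ maps from $(0,1)^l$, each of bounded $C^k$ norm.
\end{Par}

\begin{thebibliography}{BGZZ}

\bibitem[AA]{AA} A.~Aizenbud, N.~Avni, {\it Representation growth and rational singularities of the
moduli space of local systems}, Invent. Math. {\bf 204} (2016), 245--316.

\bibitem[ACK]{ACK} G.~I.~Arkhipov, V.~N.~Chubarikov, A.~A.~Karatsuba, {\it Trigonometric sums in number
theory and analysis}, de Gruyter Expositions in Mathematics {\bf 39}, 2004.

\bibitem[BGZZ]{BGZZ} S.~Basu, S.~Guo, R.~Zhang, P.~Zorin-Kranich, {\it A stationary set method for
estimating oscillatory integrals}, arXiv:2103.08844.

\bibitem[BCR]{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy, {\it Real algebraic geometry}, Springer, 1998.

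\bibitem[BG]{BG} J.~Bourgain, L.~Guth, {\it Bounds on oscillatory integral operators based on
multilinear estimates}, Geom. Funct. Anal. {\bf 21} (2011), 1239--1295.

\bibitem[Bu]{Bu} D.~Burguet, {\it A proof of Yomdin--Gromov's algebraic lemma}, Israel J. Math.
{\bf 168} (2008), 291--316.

\bibitem[CGH]{CGH} R.~Cluckers, I.~Glazer, Y.~I.~Hendel, {\it A number theoretic characterization of
$E$-smooth and (FRS) morphisms: estimates on the number of $\bZ/p^k\bZ$-points}, Algebra Number Theory
{\bf 17} (2023).

\bibitem[De]{De} J.~Denef, {\it On the degree of Igusa's local zeta function}, Amer. J. Math. {\bf 109}
(1987), 991--1008.

\bibitem[Gr]{Gr} P.~T.~Gressman, {\it Geometric averaging operators and nonconcentration inequalities},
Anal. PDE {\bf 15} (2022).

\bibitem[GZ]{GZ} S.~Guo, R.~Zhang, {\it On integer solutions of Parsell--Vinogradov systems}, Invent.
Math. {\bf 218} (2019), 1--81.

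\bibitem[Hua]{Hua} L.-K.~Hua, {\it On the number of solutions of Tarry's problem}, Acta Sci. Sinica
{\bf 1} (1952), 1--76.

\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, {\it Birational geometry of algebraic varieties}, Cambridge
Tracts in Mathematics {\bf 134}, 1998.

\bibitem[Mu]{Mu} M.~Musta\c t\u a, {\it Jet schemes of locally complete intersection canonical
singularities}, Invent. Math. {\bf 145} (2001), 397--424.

\bibitem[PPW]{PPW} S.~T.~Parsell, S.~M.~Prendiville, T.~D.~Wooley, {\it Near-optimal mean value
estimates for multidimensional Weyl sums}, Geom. Funct. Anal. {\bf 23} (2013), 1962--2024.

\bibitem[Pa]{Pa} W.~Paw\l ucki, {\it Quasi-regular boundary and Stokes' formula for a sub-analytic
leaf}, in Seminar on Deformations, Lecture Notes in Math. {\bf 1165}, Springer, 1985.

\bibitem[St]{St} E.~M.~Stein, {\it Harmonic analysis: real-variable methods, orthogonality, and
oscillatory integrals}, Princeton University Press, 1993.

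\bibitem[YC]{YC} Y.~Yomdin, G.~Comte, {\it Tame geometry with application in smooth analysis}, Lecture
Notes in Math. {\bf 1834}, Springer, 2004.

\end{thebibliography}

\end{document}
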